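\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\Osc}{\operatorname{Osc}}
\newcommand{\cube}{\{-1,1\}^n}

\title{A subexponential bound in the Aaronson--Ambainis problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every polynomial of degree $d$ that is bounded on the discrete cube is close to a decision tree of depth $e^{O(\sqrt{d\log d})}$. Consequently, if its variance is a constant, it has a variable of influence at least $e^{-O(\sqrt{d\log d})}$. It also follows that the acceptance probability of any $T$-query quantum algorithm can be approximated on most inputs with $e^{O(\sqrt{T\log T})}$ classical queries.

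Thus the exponential bounds given by the theorem of Dinur, Friedgut, Kindler and O'Donnell are not optimal. We do not reach the polynomial bounds conjectured by Aaronson and Ambainis. The proof is built on the idea behind Hatami's pseudo-juntas.
\end{abstract}

\maketitle

\noindent{\sc Keywords:} influence, bounded polynomial, decision tree, pseudo-junta, quantum query complexity.

\section{Introduction}\label{sec:intro}

A function on the discrete cube will be called \emph{bounded} if its values lie in $[-1,1]$. A polynomial of low degree can divide its variance evenly among any number of variables, as $(x_1+\dots+x_n)/\sqrt n$ does. A bounded polynomial of low degree cannot: if its variance is substantial, then some variable has an influence that is bounded from below independently of $n$. A basic question in the analysis of Boolean functions is how this lower bound depends on the degree.

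Much of the interest in the question comes from quantum computation. The acceptance probability of a quantum algorithm that makes $T$ queries is a bounded polynomial of degree at most $2T$~\cite{BBCMW}. The known exponential quantum speedups for decision problems in the query model all rely on a promise that very few inputs satisfy. A folklore conjecture says that this is unavoidable: on most inputs, a classical algorithm should be able to approximate the acceptance probability with $T^{O(1)}$ queries. (For search problems the analogous statement is false~\cite{YZ}.) Aaronson and Ambainis~\cite{AA} reduced this conjecture to a polynomial lower bound on the largest influence of a bounded polynomial.

Such a bound is known for Boolean functions, by the work of O'Donnell, Saks, Schramm and Servedio~\cite{OSSS}, and for certain completely bounded polynomials~\cite{BSW,Esc}. Defant, Masty{\l}o and P\'erez~\cite{DMP} obtained a subexponential bound when the Fourier coefficients have equal absolute values. Lovett and Zhang~\cite{LZ} found small sensitive blocks, which depend on the input, and Bhattacharya~\cite{Bha} found influential variables in random restrictions. Quantum algorithms with few rounds of adaptivity are treated in~\cite{BDST}. For general bounded polynomials, and for general quantum algorithms, the best bounds that we know of are exponential. They come from the work of Dinur, Friedgut, Kindler and O'Donnell~\cite{DFKO}; see also~\cite{OZ}.

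In this article we show that the exponential dependence is not necessary, with no assumption on the polynomial or on the algorithm.

\subsection{Notations and definitions}

We write $[n]:=\{1,\dots,n\}$, and $S^c:=[n]\setminus S$ for $S\subseteq[n]$. For $x\in\cube$, let $x_S$ be the restriction of $x$ to $S$, and let $x^S$ be the point obtained from $x$ by changing the signs of the coordinates in $S$. The uniform probability measure on $\cube$ is denoted by $\mu$. The mean $\Ex f$, the variance $\Var f$ and the norm $\|f\|_2$ of a function $f$ are taken with respect to $\mu$. Logarithms are natural. The letter $C$ and the notation $O(\cdot)$ refer to absolute constants.

The \emph{degree} of $f:\cube\to\mathbb R$ is the degree of the multilinear polynomial that represents it. Throughout, $d$ is a positive integer. We set
$$\partial_jf(x):=x_j\,\frac{f(x)-f(x^{\{j\}})}{2},\qquad \Inf_j(f):=\|\partial_jf\|_2^2,$$
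and call $\Inf_j(f)$ the \emph{influence} of the $j$-th variable. If $f$ has degree at most $d$, then its Fourier expansion gives
\begin{equation}\label{eq:total}
\Var f\le\sum_{j=1}^n\Inf_j(f)\le d\,\|f\|_2^2 .
\end{equation}

A \emph{decision tree} queries coordinates of $x$ one at a time, choosing each according to the earlier answers. Its \emph{depth} is the largest number of queries that it makes. The leaves of a tree $\mathcal T$ partition the cube into subcubes, and $\mathcal F_{\mathcal T}$ denotes the $\sigma$-algebra that they generate.

\section{Main results}\label{sec:main}

The conjecture of Aaronson and Ambainis is the following.

\begin{conjecture}[\cite{AA}]\label{conj:AA}
Every bounded function $f$ of degree at most $d$ satisfies $\max_j\Inf_j(f)\ge(\Var f/d)^{O(1)}$.
\end{conjecture}

The known bound, $\max_j\Inf_j(f)\ge(\Var f)^{O(1)}2^{-O(d)}$, follows from a junta theorem.

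\begin{theorem}[\cite{DFKO}]\label{thm:DFKO}
Let $f$ be a bounded function of degree at most $d$, and let $0<\epsilon\le1$. There is a function $h$ that depends on at most $2^{O(d)}/\epsilon^2$ coordinates and satisfies $\|f-h\|_2^2\le\epsilon$.
\end{theorem}

No junta theorem can do better than exponential, as the following standard example shows.

\begin{example}\label{ex:address}
Let $f(a,y):=y_a$, where $a\in\{-1,1\}^{d-1}$ and $y$ consists of $2^{d-1}$ further coordinates indexed by the values of $a$. Then $f$ has degree $d$ and norm $1$. Its conditional expectation given any $k$ coordinates has squared norm at most $k2^{1-d}$, so $f$ is far from every function of $2^{d-2}$ coordinates. However, once $a$ is known, only one more coordinate matters.
\end{example}

Hatami~\cite{Hat} met a similar obstacle for Boolean functions of small total influence on general product spaces, which need not be close to juntas. He overcame it by letting the set of relevant coordinates vary with the input. In his \emph{pseudo-juntas}, a group of coordinates is selected when a certain weight, computed conditionally on a small piece of information about the input, exceeds a threshold. A first moment estimate keeps the selected set small, and what stays below the threshold is shown to be negligible.

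The bound in Hatami's theorem is itself exponential, so we use his idea rather than his theorem. The weight of a coordinate will be the probability that it belongs to a local certificate, and the information on which we condition will be chosen by an extremal principle. The outcome is a set of coordinates that is influential as a whole.

\begin{definition}\label{def:osc}
The \emph{oscillation} of $f:\cube\to\mathbb R$ on a set $R\subseteq[n]$ is
$$\Osc_f(R):=\int\max_{B\subseteq R}|f(x^B)-f(x)|\,d\mu(x).$$
\end{definition}

Part (i) of the next proposition shows that a bounded polynomial cannot have large oscillation on many disjoint sets. The argument goes back to Nisan and Szegedy~\cite{NS}; see also~\cite{FHKL,LZ}.

\begin{proposition}\label{prop:markov}
Let $f$ be a bounded function of degree at most $d$, and let $x\in\cube$.
\begin{itemize}
\item[{\bf (i)}] If $B_1,\dots,B_r\subseteq[n]$ are pairwise disjoint, then $\sum_{k}|f(x^{B_k})-f(x)|\le4d^2$.
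\item[{\bf (ii)}] Let $0<\delta\le1$. If a random set $F$ contains each $j$ independently with probability $t_j\le\delta$, then $\Ex\,(f(x^F)-f(x))^2\le16\delta d^2$.
\end{itemize}
\end{proposition}

\begin{proof}
We use A.~A.~Markov's inequality: if a real polynomial $p$ of degree at most $m$ satisfies $|p|\le1$ on $[0,1]$, then $|p'|\le2m^2$ on $[0,1]$.

For (i), consider the sets $B_k$ with $f(x^{B_k})>f(x)$. Flip each of them independently with probability $t$, and let $p(t)$ be the expected value of $f$ at the resulting point. A monomial of $f$ meets at most $d$ of the sets, so $p$ is a polynomial of degree at most $d$. The sum of the positive differences equals $p'(0)$, which is at most $2d^2$. The negative differences are treated in the same way.

For (ii), let $p(t)$ be the expectation in question when every $t_j$ is replaced by $t\,t_j/\delta$. Then $p$ has degree at most $2d$, it maps $[0,1]$ into $[0,4]$, and $p(0)=0$. Applying the inequality to $p/2-1$ gives $|p'|\le16d^2$ on $[0,1]$, and so $p(\delta)\le16\delta d^2$.
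\end{proof}

In the other direction, we prove that a small set with large oscillation always exists.

\begin{theorem}[Influential sets]\label{thm:set}
Let $f$ be a bounded function of degree at most $d$ with $\Var f\ge\epsilon>0$. For every $0<\eta\le1$, there is a set $R\subseteq[n]$ such that
$$|R|\le\left(\frac{2d}{\epsilon}\right)^{C/\eta}\qquad\text{and}\qquad\Osc_f(R)\ge\frac{\epsilon}{10^3d^2}\,e^{-25\eta d}.$$
\end{theorem}

Querying such sets repeatedly leads to our main result.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $f$ be a bounded function of degree at most $d$, let $0<\epsilon\le1$, and set $\ell:=\log(2d/\epsilon)$. There is a decision tree $\mathcal T$ of depth at most $e^{C(\sqrt{d\ell}+\ell)}$ such that
$$\big\|f-\Ex[f|\mathcal F_{\mathcal T}]\big\|_2^2\le\epsilon .$$
\end{theorem}

\begin{remark}
The depth is $e^{O(\sqrt{d\log 2d})}$ when $\epsilon\ge(2d)^{-O(1)}$, and it is $e^{o(d)}$ whenever $\epsilon\ge e^{-o(d)}$. By Example~\ref{ex:address}, the queries have to be adaptive.
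\end{remark}

We collect the facts about entropy that we need in Section~\ref{sec:entropy}. Theorem~\ref{thm:set} is proved in Section~\ref{sec:set}, and Theorem~\ref{thm:main} in Section~\ref{sec:tree}.

\subsection{Influential variables and quantum algorithms}

The first corollary is a subexponential form of Conjecture~\ref{conj:AA}.

\begin{corollary}\label{cor:influence}
Let $f$ be a bounded function of degree at most $d$ with $v:=\Var f>0$, and set $\ell:=\log(2d/v)$. Then
$$\max_j\Inf_j(f)\ge e^{-C(\sqrt{d\ell}+\ell)}.$$
\end{corollary}

\begin{proof}
Let $\mathcal T$ be the tree given by Theorem~\ref{thm:main} for $\epsilon=v/2$, let $N$ be its depth, and put $h:=\Ex[f|\mathcal F_{\mathcal T}]$. Then $\Var h\ge v/2$ and $|h-\Ex f|\le2$, so $\Ex|h-\Ex f|\ge v/4$.

We now use the hybrid argument of~\cite{OSSS}. Let $x,x'$ be independent uniform points, and let $j_1,\dots,j_m$ be the coordinates that $\mathcal T$ queries on $x$. For $0\le t\le m$, let $z^{(t)}$ agree with $x$ on $j_{t+1},\dots,j_m$ and with $x'$ elsewhere. Then
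$$\Ex\big[f(z^{(0)})-f(z^{(m)})\,\big|\,x\big]=h(x)-\Ex f .$$
Condition on the first $t-1$ answers, and suppose that they lead to a further query $j_t$. The point $z^{(t-1)}$ is then uniform, since each of its coordinates is either an unread bit of $x$, taken when the tree asks for it, or a bit of $x'$. The point $z^{(t)}$ arises from it by replacing coordinate $j_t$ with an independent bit. So the conditional expectation of $|f(z^{(t-1)})-f(z^{(t)})|$ is $\Ex|\partial_{j_t}f|$. Summing over $t$ gives
$$v/4\le N\max_j\Ex|\partial_jf|\le N\max_j\Inf_j(f)^{1/2}.\qedhere$$
\end{proof}

\begin{corollary}\label{cor:quantum}
Suppose that a quantum algorithm makes $T\ge1$ queries to $x\in\cube$ and accepts with probability $p(x)$. Let $0<\alpha,\beta<1$ and $\ell:=\log(2T/(\alpha\beta))$. There is a deterministic algorithm that makes at most $e^{C(\sqrt{T\ell}+\ell)}$ queries and whose output is within $\alpha$ of $p(x)$ for at least a $1-\beta$ fraction of the inputs.
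\end{corollary}

\begin{proof}
By~\cite{BBCMW}, $p$ has degree at most $2T$. Apply Theorem~\ref{thm:main} with $\epsilon=\alpha^2\beta$, output $\Ex[p|\mathcal F_{\mathcal T}](x)$, and use Chebyshev's inequality.
\end{proof}

\section{Entropy}\label{sec:entropy}

The random variables in this section take finitely many values. We write $H$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information. Let $x$ be a random point of $\cube$, not necessarily uniform, and let $S\subseteq[n]$ be a set determined by a random variable $V$. Define
$$D(x_S|V):=\Ex|S|\,\log2-H(x_S|V).$$
This is the expected relative entropy of the conditional law of $x_S$ with respect to the uniform measure. It is nonnegative, it satisfies the chain rule, and it cannot decrease when more variables are added to the condition. For a single bit $b\in\{-1,1\}$ with mean $u$,
\begin{equation}\label{eq:bit}
u^2/2\le\log2-H(b)\le u^2 .
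\end{equation}
We also use the fact that nonnegative vectors $(a_i)$ and $(b_i)$ with equal sums satisfy
\begin{equation}\label{eq:hellinger}
\sum_ia_i\log\frac{a_i}{b_i}\ge\sum_i\big(\sqrt{a_i}-\sqrt{b_i}\big)^2 .
\end{equation}
Finally, the logarithmic Sobolev inequality of Gross~\cite{Gro} states that every real function $h$ on a discrete cube satisfies
\begin{equation}\label{eq:lsi}
\Ex[h^2\log h^2]-\Ex[h^2]\log\Ex[h^2]\le2\sum_j\Inf_j(h).
\end{equation}

Call a random set $U\subseteq[n]$ \emph{$\eta$-random} if it contains each coordinate independently with probability $\eta$. The next lemma is a form of Shearer's inequality in which $U$ may be correlated with $x$. It is closely related to hypercontractivity for the erasure channel~\cite{NW}.

\begin{lemma}\label{lem:erasure}
Let $(x,U,W)$ have any joint law in which the marginal of $U$ is $\eta$-random. Then
$$\frac\eta8\,D(x|W)\le D(x_U|U,x_{U^c},W)+I(U;x,W).$$
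\end{lemma}

\begin{proof}
Let $e_j$ be the indicator of $j\in U$, and let $V_j:=(W,x_1,\dots,x_{j-1})$. Expand the first term on the right by the chain rule, taking the elements of $U$ in increasing order. In the term of $j$, the condition determines $V_j$. Hence
$$D(x_U|U,x_{U^c},W)\ge\sum_j\Pr[e_j=1]\,D(x_j|V_j,e_j=1).$$
Since $e_1,\dots,e_n$ are independent, we also have
$$I(U;x,W)\ge\sum_jI(e_j;x,W)\ge\sum_jI(e_j;V_j,x_j).$$

Fix $j$ and condition on a value of $V_j$. For $\sigma=\pm1$, let $p_\sigma$ be the conditional probability that $x_j=\sigma$, and let $a_\sigma$ be the conditional probability that $x_j=\sigma$ and $e_j=1$. Put $a:=a_1+a_{-1}$. The $j$-th terms of the two sums above are the averages over $V_j$ of
$$T_1:=\sum_\sigma a_\sigma\log\frac{a_\sigma}{a/2}
\quad\text{and}\quad
T_2:=\sum_\sigma\left(a_\sigma\log\frac{a_\sigma}{\eta p_\sigma}+(p_\sigma-a_\sigma)\log\frac{p_\sigma-a_\sigma}{(1-\eta)p_\sigma}\right).$$
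By (\ref{eq:hellinger}),
\begin{align*}
T_1+T_2&\ge\sum_\sigma\Big(\big(\sqrt{a_\sigma}-\sqrt{a/2}\big)^2+\big(\sqrt{a_\sigma}-\sqrt{\eta p_\sigma}\big)^2\Big)
\ge\frac12\sum_\sigma\big(\sqrt{\eta p_\sigma}-\sqrt{a/2}\big)^2\\
&\ge\frac\eta4\big(\sqrt{p_1}-\sqrt{p_{-1}}\big)^2\ge\frac\eta8(p_1-p_{-1})^2 .
\end{align*}
By (\ref{eq:bit}), the average of the last expression is at least $\frac\eta8D(x_j|V_j)$. Summing over $j$ proves the lemma.
\end{proof}

\section{Influential sets: Proof of Theorem~\ref{thm:set}}\label{sec:set}

We begin by choosing a derivative $g$ of $f$ and a random point $x$ at which $|g|$ is likely to be large. The law of $x$ may be far from uniform, but only $O(\eta d)$ of its relative entropy lies in an $\eta$-random set $U$ of coordinates. The plan is to make $x$ uniform outside $U$ by flipping some coordinates. Rare flips hardly change $g$, and likely flips are harmless unless they hit a small certificate of $x$. In the second step we attach a label $W$ to $x$ and select the coordinates that have a fair chance, given $W$, of lying in the certificate. The main step shows that for an extremal label, the harmful flips usually stay inside the selected set. Undoing the flips in that set then takes a nearly uniform point to one where $|g|$ is large.

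The following parameters are used in the proof:
$$
\begin{array}{lclclclclcl}
\theta&:=&\dfrac{\epsilon}{4d^2},&\quad&\delta&:=&\dfrac{\theta^2}{1440\,d^2},&\quad&s&:=&\dfrac{760\,d}{\delta^2},\\[3mm]
M&:=&\dfrac{12\,s\,d^2}{\theta},&&\tau&:=&(M+1)^{-340/\eta}.&&&&
\end{array}
$$
Since $\epsilon\le\Var f\le1$, we have $2\le s\le M$ and $M+1\le(2d/\epsilon)^{O(1)}$.

\subsection{Step I: A derivative and its certificates}

Proposition~\ref{prop:markov} (i), applied to singletons, gives $\sum_i|\partial_if|\le2d^2$ everywhere. Together with (\ref{eq:total}), this shows that
$$\sum_i\Ex\big[(\partial_if)^21_{[|\partial_if|<\theta]}\big]\le2d^2\theta=\frac\epsilon2\le\frac12\sum_i\|\partial_if\|_2^2 .$$
So there is a coordinate $i$ such that $g:=\partial_if$ is nonzero and $\Ex[g^21_{[|g|<\theta]}]\le\frac12\|g\|_2^2$. The function $g$ is bounded and has degree at most $d$.

For the rest of this section, $x$ is a random point with density $g^2/\|g\|_2^2$ with respect to $\mu$. Thus
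\begin{equation}\label{eq:large}
\Pr[|g(x)|\ge\theta]\ge\frac12 .
\end{equation}
Let $U$ be an $\eta$-random set independent of $x$, and put $Y:=(U,x_{U^c})$. For a fixed set $S$, apply (\ref{eq:lsi}) to each restriction of $g$ to the coordinates in $S$ and average over the other coordinates. This gives $D(x_S|x_{S^c})\le2\sum_{j\in S}\Inf_j(g)/\|g\|_2^2$. Hence, by (\ref{eq:total}),
\begin{equation}\label{eq:start}
D(x_U|Y)\le2\eta d .
\end{equation}

For each $y\in\cube$, fix a maximal collection of pairwise disjoint sets $B$ with $|B|\le s$ and $|g(y^B)-g(y)|\ge\theta/3$. Let $K(y)$ be their union; we call it the \emph{certificate} of $y$. By Proposition~\ref{prop:markov} (i) the collection has at most $12d^2/\theta$ members, so $|K(y)|\le M$. By maximality,
\begin{equation}\label{eq:certificate}
|B|\le s\ \text{ and }\ B\cap K(y)=\emptyset\quad\Longrightarrow\quad|g(y^B)-g(y)|<\theta/3 .
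\end{equation}

\subsection{Step II: An extremal label}

A \emph{label} is any finitely valued random variable $W$ that is jointly distributed with $(x,U)$. Define
$$c(W):=D(x_U|Y,W)+I(U;x,W),\qquad\Phi(W):=D(x|W)-\frac{16}{\eta}\,c(W).$$
Lemma~\ref{lem:erasure} says that $D(x|W)\le\frac8\eta c(W)$. Therefore every label satisfies
$$\Phi(W)\le-\frac8\eta\,c(W)\le0 .$$
By (\ref{eq:start}) and the independence of $x$ and $U$, a constant label has $\Phi\ge-32d$.

Fix a label $W$ with
\begin{equation}\label{eq:extremal}
\Phi(W)>\sup_{W'}\Phi(W')-1 .
\end{equation}
Then $\frac8\eta c(W)\le33d$, which gives
\begin{equation}\label{eq:cost}
c(W)\le5\eta d\qquad\text{and}\qquad D(x|W)\le33d .
\end{equation}
Since $I(U;x|W)\le c(W)$, it follows that
\begin{equation}\label{eq:outside}
D(x_{U^c}|U,W)\le D(x|U,W)=D(x|W)+I(U;x|W)\le38d .
\end{equation}
These bounds do not involve $M$. This is what allowed us to fix $s$, and then $M$, in advance.

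For each value $w$ of $W$, define
$$R(w):=\big\{j\in[n]:\Pr[j\in K(x)\,|\,W=w]\ge\tau\big\}.$$
The random set $R(W)$ plays the role of the set of selected coordinates of a pseudo-junta. Since $|K(x)|\le M$,
\begin{equation}\label{eq:size}
|R(w)|\le M/\tau\le(M+1)^{341/\eta}.
\end{equation}

\subsection{Step III: Main step}

For $j\notin U$, let
$$u_j:=\Ex\big[x_j\,\big|\,U,\ W,\ (x_k:k<j,\ k\notin U)\big],$$
and put $u_j:=0$ for $j\in U$. Let $P:=\{j:|u_j|>\delta\}$ be the set of biased coordinates. It is determined by $(Y,W)$. By the chain rule, (\ref{eq:bit}) and (\ref{eq:outside}), we have $\Ex\sum_ju_j^2\le76d$. Thus $\Ex|P|\le76d/\delta^2$, and
\begin{equation}\label{eq:fewbiased}
\Pr[|P|>s]\le\frac1{10}.
\end{equation}

The next lemma says that a biased coordinate of the certificate is usually selected. Otherwise, naming such a coordinate would reveal a lot about $x$ at a small cost, and would improve the label. Conditioning until little more can be learned is a familiar device, from the pinning arguments of~\cite{Mon,RT} and the fingerprints of Kleitman and Winston~\cite{KW}.

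\begin{lemma}\label{lem:main}
We have $\Pr\big[\,|P|\le s\ \text{ and }\ P\cap K(x)\not\subseteq R(W)\,\big]\le\frac1{10}$.
\end{lemma}

\begin{proof}
Let $q$ be the probability of this event. When the event occurs, let $J$ be the least element of $(P\cap K(x))\setminus R(W)$, and otherwise let $J:=0$. We compare $W$ with the label $W':=(W,J)$.

The variable $J$ takes at most $M+1$ values given $x$, and at most $s+1$ values given $(Y,W)$. Hence
\begin{align*}
c(W')-c(W)&=I(J;x_U|Y,W)+I(J;U|x,W)\\
&\le H(J|Y,W)+H(J|x)\le2\log(M+1).
\end{align*}
On the other hand, $\Pr[J=j|W=w]\le\tau$ for every $j\in[n]$ and every $w$. Indeed this probability is zero if $j\in R(w)$, and otherwise it is at most $\Pr[j\in K(x)|W=w]<\tau$. So $H(J|W)\ge q\log(1/\tau)$, and
$$D(x|W')-D(x|W)=H(J|W)-H(J|x,W)\ge q\log(1/\tau)-\log(M+1).$$
By (\ref{eq:extremal}) we have $\Phi(W')-\Phi(W)<1$. Therefore
$$q\log(1/\tau)\le1+\Big(1+\frac{32}\eta\Big)\log(M+1)\le\frac{34}{\eta}\log(M+1)=\frac1{10}\log(1/\tau).\qedhere$$
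\end{proof}

\subsection{Step IV: Removing the bias}

We use a sequential coupling in the style of Marton~\cite{Mar}. Given $(x,U,W)$, let $F$ contain each $j$ independently with probability
$$t_j:=\frac{|u_j|}{1+|u_j|}\,1_{[x_ju_j>0]},$$
and put $z:=x^F$. Note that $F\cap U=\emptyset$, and that $t_j\le\delta$ for $j\notin P$.

\begin{lemma}\label{lem:uniform}
We have $D(z|W)\le5\eta d$.
\end{lemma}

\begin{proof}
Condition on $(U,W)$, and let $j\notin U$. Condition further on $x_k$ and $z_k$ for all $k<j$ with $k\notin U$. These $z_k$ are produced from these $x_k$ by independent coins, so $x_j$ still has mean $u_j$. If $u_j=0$, then $z_j=x_j$ is uniform. Otherwise $z_j$ has the sign of $u_j$ with probability $\frac{1+|u_j|}2\cdot\frac1{1+|u_j|}=\frac12$. It follows that $z_{U^c}$ is uniform given $(U,W)$.

Moreover $z_U=x_U$, and $z_{U^c}$ is independent of $x_U$ given $(Y,W)$. Hence
$$D(z|W)\le D(z|U,W)=D(x_U|U,W,z_{U^c})\le D(x_U|Y,W,z_{U^c})=D(x_U|Y,W).$$
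The last quantity is at most $c(W)$, so (\ref{eq:cost}) applies.
\end{proof}

For each value $w$ of $W$, define
$$A(w):=\big\{y\in\cube:\ |g(y^B)|\ge\theta/3\ \text{ for some }B\subseteq R(w)\big\}.$$

\begin{lemma}\label{lem:success}
We have $\Pr[z\in A(W)]\ge\frac15$.
\end{lemma}

\begin{proof}
Partition $F$ into
$$F_0:=F\cap R(W),\qquad F_1:=(F\cap P)\setminus R(W),\qquad F_2:=F\setminus(P\cup R(W)).$$
Given $(x,U,W,F_1)$, the set $F_2$ contains each coordinate independently with probability at most $\delta$. So Proposition~\ref{prop:markov} (ii), applied to $g$ at the point $x^{F_1}$, gives
\begin{equation}\label{eq:light}
\Pr\big[|g(x^{F_1\cup F_2})-g(x^{F_1})|\ge\theta/3\big]\le\frac{144\,\delta d^2}{\theta^2}=\frac1{10}.
\end{equation}
By (\ref{eq:large}), (\ref{eq:fewbiased}), Lemma~\ref{lem:main} and (\ref{eq:light}), with probability at least $\frac12-\frac3{10}=\frac15$ all of the following hold:
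$$|g(x)|\ge\theta,\quad|P|\le s,\quad P\cap K(x)\subseteq R(W),\quad|g(x^{F_1\cup F_2})-g(x^{F_1})|<\theta/3 .$$
In this case $F_1$ has at most $s$ elements and is disjoint from $K(x)$, so $|g(x^{F_1})-g(x)|<\theta/3$ by (\ref{eq:certificate}). Thus $|g(x^{F_1\cup F_2})|\ge\theta/3$. Since $x^{F_1\cup F_2}=z^{F_0}$ and $F_0\subseteq R(W)$, we get $z\in A(W)$.
\end{proof}

\subsection{Step V: Finishing the proof}

The quantity $D(z|W)$ is the relative entropy of the law of $(z,W)$ with respect to the product of $\mu$ and the law of $W$. Let $m:=\max_w\mu(A(w))$. The event $z\in A(W)$ has probability at least $\frac15$ under the first measure, by Lemma~\ref{lem:success}, and at most $m$ under the second. The data processing inequality and Lemma~\ref{lem:uniform} give
$$\frac15\log\frac1m-\log2\le D(z|W)\le5\eta d .$$
So some $w$ satisfies $\mu(A(w))\ge\frac1{32}e^{-25\eta d}$.

Put $R:=R(w)\cup\{i\}$, where $g=\partial_if$. By (\ref{eq:size}), $|R|\le(2d/\epsilon)^{C/\eta}$. If $y\in A(w)$, then for some $B\subseteq R(w)$ the values $f(y^B)$ and $f(y^{B\triangle\{i\}})$ differ by at least $2\theta/3$. One of them therefore differs from $f(y)$ by at least $\theta/3$. We conclude that
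$$\Osc_f(R)\ge\frac\theta3\,\mu(A(w))\ge\frac{\epsilon}{384\,d^2}\,e^{-25\eta d},$$
which proves Theorem~\ref{thm:set}.

\section{Decision trees: Proof of Theorem~\ref{thm:main}}\label{sec:tree}

Set
$$\eta:=\min\big\{1,\sqrt{\ell/d}\big\},\qquad r:=\Big(\frac{4d}\epsilon\Big)^{C/\eta},\qquad\gamma:=\frac{\epsilon\,e^{-25\eta d}}{2\cdot10^3d^2},\qquad k:=\Big\lceil\frac{8d^2}{\gamma\epsilon}\Big\rceil,$$
where $C$ is the constant of Theorem~\ref{thm:set}.

Consider the following procedure, which works in rounds. At the start of a round, let $f'$ be the restriction of $f$ to the subcube determined by the answers so far. It is a bounded function of the free coordinates, of degree at most $d$. If $\Var f'<\epsilon/2$, stop. Otherwise, Theorem~\ref{thm:set} provides a set $R$ of at most $r$ free coordinates with $\Osc_{f'}(R)\ge\gamma$. Query all of them.

Let $x$ be uniform, and let $R_1,\dots,R_{m(x)}$ be the sets queried on $x$. They are pairwise disjoint, so by Proposition~\ref{prop:markov} (i),
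$$\sum_{t=1}^{m(x)}\max_{B\subseteq R_t}|f(x^B)-f(x)|\le4d^2 .$$
Condition on answers to the first $t-1$ rounds that lead to a $t$-th round. Then $x$ is uniform on the corresponding subcube, so the $t$-th term has conditional expectation at least $\gamma$. Taking expectations gives $\gamma\,\Ex[m(x)]\le4d^2$, and hence $\Pr[m(x)>k]\le\epsilon/2$.

Let $\mathcal T$ be the tree obtained by cutting the procedure off after $k$ rounds. The quantity $\|f-\Ex[f|\mathcal F_{\mathcal T}]\|_2^2$ is the expected variance of $f$ on the leaf containing $x$. This variance is less than $\epsilon/2$ if $m(x)\le k$, and it is at most $1$ in any case. Therefore
$$\big\|f-\Ex[f|\mathcal F_{\mathcal T}]\big\|_2^2\le\frac\epsilon2+\Pr[m(x)>k]\le\epsilon .$$
Finally, the depth of $\mathcal T$ is at most $rk$, and
$$\log(rk)=O(\ell/\eta+\eta d+\ell)=O(\sqrt{d\ell}+\ell).$$

\section{Concluding remarks}\label{sec:concl}

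\begin{itemize}
\item Conjecture~\ref{conj:AA} does not follow from our results, and neither does a bound of the form $e^{d^{o(1)}}$ in Theorem~\ref{thm:main}. The square root comes from balancing the entropy $\eta d$ in (\ref{eq:start}) against the factor $1/\eta$ lost in Lemma~\ref{lem:erasure}. By the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:influence}, the conjecture would follow if the set in Theorem~\ref{thm:set} could be chosen with $|R|$ and $1/\Osc_f(R)$ both polynomial in $d/\epsilon$.

\item If the degree is replaced by the total influence $\sum_j\Inf_j(f)$, the square root cannot be improved. This is shown by the functions of Ajtai and Linial~\cite{AL}, and also by the following simple function.

Let $g$ be the conjunction of two formulas on disjoint variables: an OR of $2^w$ disjoint ANDs of width $w^2$, and an AND of $w2^w$ disjoint ORs of width $w$. Then $p:=\Pr[g=1]=\Theta(2^{w-w^2}e^{-w})$. Let $f$ be the OR of $\lceil1/p\rceil$ disjoint copies of $g$, so that $\Pr[f=1]\to1-1/e$ as $w\to\infty$. It has $n=2w^22^w\lceil1/p\rceil$ variables, each of influence $O(2^{-w}p)=O(w^2/n)$. A set of at most $2^w$ coordinates meets at most $2^w$ copies of $g$, and leaves at least $(w-1)2^w$ of the ORs of width $w$ untouched in each of them. So with probability at least $1-2^we^{1-w}$, no change within this set alters $f$.

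Here $\log n=\Theta(w^2)$, so all the influences are $O(\log n/n)$. The example therefore also disproves \cite[Conjecture 2.6]{Fri} in the form recorded by Kahn and Kalai~\cite{KK}, namely that such a monotone function can be made almost constant by fixing $O(\log n)$ coordinates.
\end{itemize}

\end{document}
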